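\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\swap}{\mathsf{Swap}}
\newcommand{\mcC}{\mathcal C}
\newcommand{\mcF}{\mathcal F}
\newcommand{\mcN}{\mathcal N}
\newcommand{\mcS}{\mathcal S}
\newcommand{\mcX}{\mathcal X}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Monitored random circuits]{The volume-law phase of monitored random quantum circuits in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that random brickwork circuits of qubits on the $d$-dimensional lattice, $d\ge1$, have a volume-law phase when the qubits are measured at a small positive rate. The gates may be Haar distributed, uniform Clifford, or drawn from any unitary $2$-design, and the outcomes follow the Born rule. The entropy of a cube grows linearly in time until it is proportional to the volume, and stays of that order at all later times. A maximally mixed state keeps an extensive entropy for a time exponential in the number of qubits. Together with the known percolation bound at high rates, this establishes the existence of the measurement-induced phase transition predicted by Li, Chen and Fisher and by Skinner, Ruhman and Nahum. The proof treats the volume law as a unique continuation property of Pauli strings. It adapts the cone property and the site-mixed martingale used by Liu, Shi and Zhang for the Anderson--Bernoulli model.
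\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and related results}

Local unitary gates create entanglement, and local measurements destroy it. Li, Chen and Fisher \cite{LCF18,LCF19} and Skinner, Ruhman and Nahum \cite{SRN19} studied this competition in a random circuit of nearest-neighbor gates, in which every qubit is measured with probability $p$ after every layer. They predicted a {\bf measurement-induced phase transition}: conditionally on the outcomes, the late-time entropy of a region is proportional to its volume for small $p$, and to its boundary for large $p$. Gullans and Huse \cite{GH20} gave a second formulation, in which a mixed initial state needs an exponentially long time to purify when $p$ is small. We refer to \cite{FKNV23} for a survey.

The area law for large $p$ is elementary, because the unmeasured wires do not percolate \cite{SRN19}; see \cite{Aha00} for an earlier argument of this kind. Percolation also describes the Schmidt rank for generic gates. However, it gives only upper bounds for the von Neumann entropy, and it does not determine even the rank for Clifford gates. The survival of the volume law is not obvious. Gates change the entropy of a region only through its boundary, whereas measurements act on its whole volume (cf.\ \cite{CNPS19}).

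The accepted explanation is that the gates hide information from the measurements, as an error-correcting code does \cite{CBQA20,GH20,FVVY21}. It is supported by simulations and by replica mappings to spin models, which become tractable when the local Hilbert space dimension tends to infinity \cite{BCA20,JYVL20}. Models without lattice geometry have also been analyzed, such as circuits of global random unitaries \cite{FHH21} and trees \cite{NRSR21}.

The closest rigorous results known to us concern the entanglement left after measuring most of the output of a shallow two-dimensional circuit. Bene Watts, Gosset, Liu and Soleimanifar \cite{BGLS25} obtained long-range entanglement for coarse-grained Clifford circuits whose gates act on logarithmically many qubits. McGinley, Ho and Malz \cite{MHM25} obtained it for several architectures and tensor networks of sufficiently large constant depth or bond dimension, through a replica-free expansion in self-avoiding domain walls.

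{\bf For the original model, with qubits, two-qubit gates and a fixed rate $p>0$, the existence of the volume-law phase has to our knowledge remained unproved in every dimension.} The obstacle is the Born rule. Second moments of the circuit are computable, but they weight a measurement record by the square of its probability. Removing this bias directly costs a factor exponential in the space-time volume, while the effect to be detected is only exponential in the spatial volume.

We solve this problem with an idea from the theory of random Schr\"odinger operators. Liu, Shi and Zhang \cite{LSZ26} start from the cone property (cf.\ \cite{LZ22}), which keeps a solution from vanishing along just one chain of sites. They reveal the randomness along this chain, whose sites are themselves random, and apply a martingale inequality. This gives localization for the hierarchical Anderson--Bernoulli model. It also gives a full-dimensional unique continuation theorem for solutions with prescribed initial data. Li, Liu and Zhang \cite{LLZ26} later obtained a version uniform in the data, and used it to prove localization near the spectral edge for the standard model on $\Z^d$. In the present paper, Pauli strings play the role of solutions.

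\subsection{The monitored circuit}\label{model}

Let $d\ge1$, let $L$ be even, and place a qubit at each site of $V=(\Z/L\Z)^d$. For $1\le i\le d$ and $\epsilon\in\{0,1\}$, the pairs $\{x,x+\mathbf e_i\}$ with $x_i\equiv\epsilon\pmod2$ form a perfect matching of $V$. We fix an order of these $2d$ matchings and repeat it periodically.

In {\bf layer} $t=1,2,\dots$, a random gate $U\in\mathrm U(4)$ acts on each pair of the $t$-th matching. The gates are independent, and each has the law of a {\bf unitary $2$-design}. This means that $\E[U^{\otimes2}B(U^*)^{\otimes2}]$ equals its Haar average for every matrix $B$. The laws need not be identical. Haar measure and the uniform measure on the Clifford group are examples.

Each point $(x,t)$ is {\bf marked} with probability $p$, independently of everything else. After layer $t$, the qubits $x$ with $(x,t)$ marked are measured in the computational basis. \emph{Time $t$} refers to the moment just after these measurements.

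Given a deterministic initial state $\rho_0$, let $\rho_T$ be the state at time $T$ conditioned on all the outcomes, and let $\rho_{T,A}$ be its restriction to $A\subset V$. The symbols $\P$ and $\E$ refer to the gates, the marks and the Born-distributed outcomes. For $0\le\alpha\le\infty$, we write $S_\alpha$ for the R\'enyi entropy of order $\alpha$, so that $S_1$ is the von Neumann entropy.

\subsection{Main results}

\begin{thm}[{\bf Volume law}]\label{volume}
For every $d\ge1$ there are $p_0,c,C>0$, depending only on $d$, with the following property. Let $p\le p_0$, let $\rho_0$ be arbitrary, and let $A=\{0,\dots,a-1\}^d$ with $C\le a\le L/2$. Then for every $T\ge C$,
\[
\E\,\big(\tr\rho_{T,A}^2\big)^{1/2}\le\exp\{-c\,a^{d-1}(a\wedge T)\}.
\]
\end{thm}

\begin{thm}[{\bf Exponentially slow purification}]\label{purification}
For every $d\ge1$ there are $p_0,c,C>0$, depending only on $d$, with the following property. If $p\le p_0$, $L\ge C$ and $\rho_0$ is maximally mixed, then
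\[
\E\,\big(\tr\rho_T^2\big)^{1/2}\le\exp\{-cL^d\}\qquad\text{for all }T\le\exp\{cL^d\}.
\]
\end{thm}

\begin{rmk}\label{entropies}
Every state satisfies $S_\alpha\ge S_\infty\ge-\log(\tr\rho^2)^{1/2}$. By the inequalities of Jensen and Markov, a bound $\E(\tr\rho^2)^{1/2}\le e^{-s}$ therefore gives
\[
\E S_\alpha\ge s,\qquad\P(S_\alpha\le s/2)\le e^{-s/2}\qquad(0\le\alpha\le\infty).
\]
\end{rmk}

\begin{rmk}\label{sharp}
Both theorems have the right order. A gate crossing the boundary of $A$ multiplies the Schmidt rank by at most $4$, and a measurement cannot increase it. Hence $S_0(\rho_{T,A})\lesssim a^{d-1}(a\wedge T)$ for a pure product initial state. Also, all the qubits are measured after a given layer with probability $p^{L^d}$, so the mean purification time is at most $p^{-L^d}$.
\end{rmk}

Adding the percolation bound recalled in Appendix \ref{appendix}, we obtain both phases.

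\begin{cor}[{\bf Measurement-induced phase transition}]\label{transition}
Let $\rho_0$ be a pure product state, let $A$ be as in Theorem \ref{volume}, and let $T\ge a$ and $0\le\alpha\le\infty$. Then
\[
\E S_\alpha(\rho_{T,A})\ge c\,a^d\quad\text{if }p\le p_0,\qquad
\E S_\alpha(\rho_{T,A})\le C(d,p)\,a^{d-1}\quad\text{if }p>\tfrac23.
\]
\end{cor}

Our $p_0$ is very small. We do not prove that a single critical point separates the two phases.

\subsection{New ingredients of proof}

Expand the state in Pauli strings. The strings that contribute to $\rho_{T,A}$ are trivial outside $A$, while a typical string on $A$ is dense there. We show that an interface between dense and sparse regions of space-time has a cost proportional to its area.

\begin{itemize}
\item For a prescribed string, the smallness comes from a unique continuation theorem (Theorem \ref{UC}) modeled on \cite[Theorem 2.6 and Appendix A]{LSZ26}. A cone property produces a chain of sites inside the support, and the gates met by the chain form a site-mixed martingale. For $d=1$, the same bias drives the known motion of the ends of a string \cite{NVH18,KRPS18}. We steer the chain and run many chains in parallel, which gives a bound of volume order in every dimension.

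\item The data entering a region of the circuit are a superposition of exponentially many strings, too many for a union bound. This is the analogue of \cite[Problem 2.7]{LSZ26}, and our solution differs from that of \cite{LLZ26}. In a dual basis, the gates act as a second Markov chain. The number of discrepancies between two copies of it never increases, and it drops with positive probability at adaptively chosen sites. We treat this number as \cite[Section 4]{LSZ26}, following Imbrie \cite{Imb21}, treats the number of resonant eigenvalues. The resulting estimate holds for arbitrary data (Theorem \ref{uniform}).

\item We take second moments only inside bounded regions which lie on the interface and contain no measurement. Once these are cut out, the rest of the circuit is a normalized quantum process, and its Born weights sum to one (Proposition \ref{elimination}). No error of space-time volume order appears, and a Peierls argument concludes. Summing over domain walls in order to avoid replicas is an idea of \cite{MHM25}.
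\end{itemize}

\subsection{Notations}
\begin{itemize}
\item We write $f\lesssim g$ if $f\le Cg$ with $C$ depending only on $d$. Also, $a\wedge b=\min\{a,b\}$ and $a\vee b=\max\{a,b\}$.
\item Distances are taken in the norm $|x|=\max_i|x_i|$, and $B(x,s)=\{y:|y-x|\le s\}$. Cardinality is denoted by $\#$.
\item $\|\cdot\|$ is the operator norm, and $\|\cdot\|_2$ is the Euclidean or Hilbert--Schmidt norm.
\item A {\bf string} on $\Lambda\subset V$ is a tensor product $P=\bigotimes_{x\in\Lambda}P_x$ of Pauli matrices $P_x\in\{I,X,Y,Z\}$. Its support is $\{x:P_x\ne I\}$. If $\swap_\Lambda$ exchanges two copies of the qubits in $\Lambda$, then
\begin{equation}\label{swap}
\sum_{P\text{ on }\Lambda}P\otimes P=2^{\#\Lambda}\,\swap_\Lambda .
\end{equation}
\end{itemize}

\subsection{Structure of the paper}

Section \ref{sec UC} proves unique continuation for a prescribed string, and Section \ref{sec uniform} makes it uniform in the data. Neither section involves measurements. They enter in Section \ref{sec proof}, where Theorems \ref{volume} and \ref{purification} are proved. Appendix \ref{appendix} contains the area law.

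\section{The transversality analysis}\label{sec UC}

\subsection{Cone property}

The {\bf matrix} of a linear map $\mathcal E$ on operators is defined by $\mathcal E(P)=\sum_{P'}e(P,P')P'$. For conjugation by a gate $U$, it is the real matrix $e(P,P')=\frac14\tr(P'UPU^*)$. The $2$-design property gives the standard identity
\begin{equation}\label{second moment}
\E\big[e(P,P')\,e(\tilde P,\tilde P')\big]=\mathbf 1_{\{P=\tilde P,\ P'=\tilde P'\}}\,G(P,P'),
\end{equation}
where
\[
G(P,P')=\begin{cases}1,&P=P'=I\otimes I,\\ 1/15,&P\ne I\otimes I\text{ and }P'\ne I\otimes I,\\ 0,&\text{otherwise.}\end{cases}
\]
Indeed, one may compute the left side with a uniform Clifford gate. Its law is invariant under multiplication by strings on either side, which removes the off-diagonal terms. Moreover, the Clifford group permutes the $15$ nontrivial strings transitively, up to sign.

The {\bf Pauli chain} of a circuit is the Markov chain on strings which applies $G$ independently at each gate (cf.\ \cite{ODP07,HL09}). Since $G$ is symmetric, the transition matrices of this chain are doubly stochastic. Their transposes describe the circuit read backwards.

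\begin{prop}[{\bf Cone property}]\label{cone}
Suppose that a gate acts on $\{x,x'\}$, and that $x$ belongs to the support of the Pauli chain before the gate. Then $x$ or $x'$ belongs to the support after the gate. Given the past, each of the two does so with probability $4/5$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{cone}]
The output is uniform on the $15$ nontrivial strings, and $12$ of them are nontrivial at a given site.
\end{proof}

\subsection{The unique continuation result}

All the scales are functions of one integer $r$:
\begin{equation}\label{scales}
R=\lceil r^{1-\frac1{2d}}\rceil,\quad\tau=2dR,\quad h=5^\tau,\quad\ell=6^\tau r,\quad H=40d\ell,\quad N=(\ell/r)^d .
\end{equation}
Note that $\log H=o(r)$. The basic small parameter is
\[
\eta=\exp\{-4^{-d-4}\,rN\}.
\]
We always assume that $r$ is large in terms of $d$. It will be fixed in Section \ref{sec contours}, and until then no implicit constant depends on it.

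\begin{Def}
A {\bf block} is a lattice cube of side $\ell$. It is divided into $N$ {\bf cells} of side $r$. A cell is \emph{occupied} by a string if it meets the support. A string is {\bf active} on the block $Q$ if it occupies at least $N/2$ cells of $Q$, and {\bf inactive} on $Q$ otherwise.
\end{Def}

\begin{thm}[{\bf Unique continuation for a prescribed string}]\label{UC}
Let $Q,Q'$ be blocks with $\diam(Q\cup Q')\le3\ell$, and let $x_*\in Q\cup Q'$. Consider $H$ consecutive layers, read forwards or backwards. Gates which do not touch $B(x_*,4\ell)$ may be deleted. If the Pauli chain starts from a string which is active on $Q$, then
\[
\P(\text{the final string is inactive on }Q')\le\eta^6 .
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{UC}]
Index the cells of each block by $\{1,\dots,\ell/r\}^d$. Choose a set $\mcS$ of at least $2^{-d-1}N$ initially occupied cells of $Q$ whose indices are all congruent modulo $2\Z^d$. For now, fix a shift $v\in\Z^d$, and consider those $s\in\mcS$ for which $s+v$ is an index.

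\medskip\noindent{\bf(Step 1: the chains.)}
Let $o_s$ be the center of the cell $s$ of $Q$, and $o_s'$ the center of the cell $s+v$ of $Q'$. Pick a point $x_0$ of the initial support in the first cell. Let $y_t$ be the coordinatewise integer part of $x_0+\frac tH(o'_s-x_0)$.

We construct a site $x_t$ in the support after $t$ layers. The gate of layer $t$ which contains $x_{t-1}$ has two sites, differing in one coordinate $i$. The \emph{preferred} site is the one whose $i$-th coordinate is closer to that of $y_{t-1}$. If it belongs to the new support, we take it as $x_t$ and set $\xi_t=-1$. Otherwise we take the other site and set $\xi_t=1$. By Proposition \ref{cone}, $x_t$ belongs to the support in both cases.

The chain \emph{fails}, and is stopped, as soon as $|x_t-y_t|>r/4$. If it does not fail, then the final string occupies the cell $s+v$ of $Q'$.

Until it fails, the chain stays within $3r/4+1$ of $o_s+\frac tH(o_s'-o_s)$, and in particular inside $B(x_*,4\ell)$. The vector $o_s'-o_s$ does not depend on $s$, and the points $o_s$ are at least $2r$ apart. Hence different chains use different gates. These gates are selected by the past, so Proposition \ref{cone} applies to each of them. We continue the sequence $\xi$ of a stopped chain with auxiliary variables. Then the variables $\xi_t$ of all the chains are i.i.d., with mean $-3/5$.

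\medskip\noindent{\bf(Step 2: one chain.)}
Suppose that $(x_t-y_t)_i>r/4$; the other sign is symmetric. Let $t_1-1$ be the last earlier time at which this deviation is at most $0$. The deviation is at most $2$ at time $t_1$, and at least $1$ throughout $[t_1,t]$. Let $\xi^{(1)},\dots,\xi^{(k)}$ be the variables of the layers of direction $i$ in $(t_1,t]$. In all of these layers, the preferred site is the lower one.

Consecutive layers of direction $i$ have opposite parities. Hence, if the $j$-th of these gates has midpoint $\mu$ in coordinate $i$, the chain moves to $\mu+\xi^{(j)}/2$, and the next gate has midpoint $\mu+\xi^{(j)}$. It follows that
\[
(x_t-x_{t_1})_i\le1+\sum_{j\le k}\xi^{(j)}.
\]
On the other hand, $t-t_1\le d(k+2)$ and $3\ell/H\le1/(10d)$, so $|y_t-y_{t_1}|\le k/10+2$. Therefore $\sum_{j\le k}\xi^{(j)}\ge r/4-5-k/10$, that is,
\begin{equation}\label{run}
\sum_{j\le k}\Big(\xi^{(j)}+\frac35\Big)\ge\frac r4-5+\frac k2 .
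\end{equation}
For a fixed direction and a fixed run of layers, the Azuma--Hoeffding inequality bounds the probability of \eqref{run} by
\[
\exp\{-(r/4-5+k/2)^2/(2k)\}\le e^{5-r/4}.
\]
There are at most $dH^2$ runs. Thus failure is contained in an event which depends only on the variables $\xi$ of that chain, and which has probability at most $dH^2e^{5-r/4}\le e^{-r/5}$.

\medskip\noindent{\bf(Step 3: all chains.)}
Suppose that more than $N/2$ cells of $Q'$ are unoccupied at the end. There are at most $2^dN$ differences of two indices. By averaging, there is a shift $v$ such that $\mcS+v$ contains at least $\#\mcS/2^{d+1}\ge4^{-d-1}N$ unoccupied cells. All the corresponding chains fail. A union bound over $v$ and over the set of failing chains bounds the probability of this event by
\[
2^dN\cdot2^N\exp\{-4^{-d-1}rN/5\}\le\eta^6.\qedhere
\]
\end{proof}

Let $\Pi^1_Q$ be the linear map which fixes the strings that are active on $Q$ and annihilates the others. Let $\Pi^0_Q=\mathrm{id}-\Pi^1_Q$. We use the same symbols for the matrices of these maps, which are diagonal. The maps are not quantum channels, but the next lemma controls the cost of inserting them into a circuit.

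\begin{lem}\label{projections}
Let $Q$ be a block.
\begin{enumerate}
\item Each $\Pi_Q^\sigma$ is a linear combination of conjugations by strings on $Q$, with coefficients of total absolute value at most $3^N$.
\item The operator $\swap^0_Q:=2^{-\ell^d}\sum_{P\text{ inactive}}P\otimes P$, where $P$ runs over strings on $Q$, satisfies $\|\swap_Q^0\|\le\eta^2$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{projections}]
For $D\subset Q$, let $E_D$ be the average of the conjugations by strings on $D$. It fixes the strings that are trivial on $D$ and annihilates the others. The projection onto the strings whose set of occupied cells is $\mcS$ equals $\prod_{s\in\mcS}(\mathrm{id}-E_s)\prod_{s\notin\mcS}E_s$. Expanding gives
\[
\Pi^\sigma_Q=\sum_Dc_DE_D,\qquad\sum_D|c_D|\le\sum_{\mcS}2^{\#\mcS}=3^N,
\]
which proves (1). For $\sigma=0$, only sets with $\#D\ge\ell^d/2\ge rN/2$ occur. By \eqref{swap}, $\swap_Q^0=\sum_Dc_D2^{-\#D}\swap_{Q\setminus D}$. Its norm is at most $3^N2^{-rN/2}\le\eta^2$.
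\end{proof}

\section{Unique continuation uniformly in the data}\label{sec uniform}

\subsection{Lenses and walls}

Fix a space-time point $(x_*,t_*)$ and put $\kappa(x)=2H-|x-x_*|$. For a gate $g$ on $\{x,x'\}$, put $\kappa(g)=\kappa(x)\wedge\kappa(x')$, and let $t(g)$ be its layer.

\begin{Def}
The {\bf lens} centered at $(x_*,t_*)$ is the set of gates with $|t(g)-t_*|\le\kappa(g)$. Its {\bf core} consists of those of its gates with $|t(g)-t_*|\le(\kappa(g)-h)\vee0$. Its remaining gates with $t(g)<t_*$ form the {\bf lower crust}, and those with $t(g)>t_*$ form the {\bf upper crust}.
\end{Def}

Let $\Lambda$ be the set of qubits touched by the lens, and let $n=\#\Lambda$. Then $(4H-1)^d\le n\le(4H+1)^d$. For any gate $g$ acting on $x$, we have $\kappa(g)\in\{\kappa(x)-1,\kappa(x)\}$. Hence the gates of the lens occupy consecutive layers on each qubit, and they come in the order lower crust, core, upper crust. So the lens is a circuit on $\Lambda$, and it is the composition of these three parts.

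\begin{Def}
A {\bf wall} in the lens is the insertion of $\Pi_Q^\sigma$ at time $t_*$, together with $\Pi_{Q'}^{1-\sigma}$ at time $t_*$ or $t_*+H$. Here $\sigma\in\{0,1\}$, and $Q,Q'$ are blocks with $x_*\in Q$ and $\diam(Q\cup Q')\le3\ell$.
\end{Def}

Let $e(P,P')$ be the matrix of a lens with a wall. It is a sum over all labelings of the wire segments by Pauli matrices. Every segment is adjacent to a gate, so \eqref{second moment} shows that distinct labelings are orthogonal in $L^2(\P)$. Therefore
\begin{equation}\label{lens moment}
\E\big[e(P,P')\,e(\tilde P,\tilde P')\big]=\mathbf 1_{\{P=\tilde P,\ P'=\tilde P'\}}\,w(P,P'),\qquad w=w_-w_0w_+ .
\end{equation}
Here $w_-$ and $w_+$ are the transition matrices of the Pauli chain through the lower and upper crusts. The matrix $w_0$ is that of the core, with the two projections inserted. We associate with $w$ the following operator on four copies of the qubits in $\Lambda$:
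\[
W=\sum_{P,P'}w(P,P')\,(P\otimes P)\otimes(P'\otimes P').
\]

\begin{thm}[{\bf Uniform cost of a wall}]\label{uniform}
For every lens with a wall, $\|W\|\le\eta^2$.
\end{thm}

The rest of this section is devoted to the proof.

\subsection{The dual chain}

On two copies of one qubit, the four operators $P\otimes P$ are diagonal in the Bell basis. This basis consists of one singlet and three triplets. Let $\chi_b(P)=\pm1$ be the eigenvalue on the Bell state $b$. The singlet has $\chi_b(X)=\chi_b(Y)=\chi_b(Z)=-1$, and each triplet has exactly one of these three values equal to $-1$. Hence
\[
\sum_P\chi_b(P)\chi_{b'}(P)=4\cdot\mathbf 1_{\{b=b'\}},\qquad
\sum_P\chi_b(P)=\begin{cases}-2,&b\text{ is the singlet},\\ 2,&b\text{ is a triplet}.\end{cases}
\]
For a configuration $b=(b_x)_{x\in\Lambda}$ of Bell states, put $f_b(P)=2^{-n}\prod_x\chi_{b_x}(P_x)$. The $f_b$ form an orthonormal basis of the functions of strings. This change of basis is familiar from the shadow enumerators of quantum codes \cite{Rai99}. The operator $W$ is diagonal in the product Bell basis, and reading off its eigenvalues gives
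\begin{equation}\label{norm W}
\|W\|=4^n\max_{b,b'}|\langle f_b,wf_{b'}\rangle| .
\end{equation}

The matrix $G$ of one gate is the orthogonal projection onto the span of two functions, the indicator of $I\otimes I$ and the constant $1$. In the two-qubit basis $(f_b)$, the first has constant coordinates. The second has coordinates $\pm1$, according to the parity of the number of singlets. So $G$ is a stochastic matrix in the new basis too:
\begin{quote}
\emph{a gate resamples its two Bell states uniformly, keeping the parity of the number of singlets.}
\end{quote}
There are $10$ even pairs and $6$ odd pairs. We call the resulting Markov chain the {\bf dual chain}. It preserves the uniform measure on the $4^n$ configurations.

\subsection{A martingale type argument}

\begin{lem}\label{smoothing}
Run the dual chain from any configuration, either forwards through the lower crust or backwards through the upper crust. Then every final configuration has probability at most $4^{-n}\exp\{r^{2/3}N\}$.
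\end{lem}

\begin{proof}[Proof of Lemma \ref{smoothing}]
The two cases differ only by the order of the matchings, so we consider the lower crust. Put $u(x,t)=\kappa(x)+t-t_*$. By definition,
\begin{equation}\label{in crust}
\text{if $t<t_*$ and $1\le u(x,t)\le h-1$, the gate of layer $t$ on $x$ is in the lower crust.}
\end{equation}

\medskip\noindent{\bf(Step 1: a monotone count.)}
We couple the chain with a stationary copy. Place a \emph{particle} at each site where exactly one of the two copies has a singlet.

If a gate contains no particle or two particles, the parities agree, and we give both copies the same output. If it contains one particle, we sample the output of the even copy and choose one of the two sites by a fair coin. The output of the odd copy is obtained by changing the state at that site, from a triplet to the singlet or from the singlet to a uniform triplet. By symmetry, this output is uniform on the $6$ odd pairs.

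Thus particles are never created, two particles on one gate annihilate, and a lone particle stays or crosses the gate with probability $1/2$. We may give each particle its own independent coin for each layer. After a gate, the two copies agree on its sites, except where there is a particle.

Call a particle a \emph{survivor} if it is present at the final time $t_*-1$, at a site with $\kappa\ge h$. We will prove that
\begin{equation}\label{survivors}
\P\big(\text{there are at least }20nR^{-d}\text{ survivors}\big)\le4^{-n}.
\end{equation}

\medskip\noindent{\bf(Step 2: strict decrease with positive probability.)}
Tile space by cubes of side $R$. Call a pair $(D,t)$ \emph{open} if $D$ is a tile, $t$ is a multiple of $\tau$ with $t+\tau<t_*$, and $u(x,t)\in[h/4,h/2]$ for some $x\in D$. In that case, by \eqref{in crust}, every gate touching $D$ in the layers $t+1,\dots,t+\tau$ is in the lower crust. In particular, $D\subset\Lambda$.

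A \emph{trial} takes place at each open pair $(D,t)$ for which $D$ contains at least two particles at time $t$. Select two of them by a fixed rule. Prescribe their next $\tau$ coins so that the first stays in place, while the second crosses a gate exactly when this reduces their $\ell^1$ distance. The trial \emph{succeeds} if the coins take these values.

Under this prescription, every nonzero coordinate difference decreases at least once in any $2d$ consecutive layers. Since $\tau=2dR$, the two particles reach a common gate within $\tau$ layers, unless one of them is annihilated earlier. So each success removes at least one of its two particles, and there are at most $n$ successes in total.

The locations of the trials depend on the past. However, simultaneous trials involve different particles, and every trial uses fresh coins. List the trials chronologically, and continue the list with auxiliary trials. Then the successes are i.i.d., with probability $4^{-\tau}$. Let $k=6\cdot4^\tau n$, and let $\zeta$ be the number of successes among the first $k$ trials. We obtain
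\begin{equation}\label{trials}
\P(\text{at least $k$ trials take place})\le\P(\zeta\le n)\le2^n\,\E2^{-\zeta}\le2^ne^{-3n}\le4^{-n}.
\end{equation}

\medskip\noindent{\bf(Step 3: many survivors force many trials.)}
Along the path of a survivor, $u$ increases by $0$, $1$ or $2$ in each layer. It is negative at time $t_*-2H-1$, and at least $h-1$ at time $t_*-1$. So it lies in $[h/4,h/2]$ for at least $h/8-1$ consecutive times $t$, all of which satisfy $t+\tau<t_*$. Therefore every survivor is present in at least $h/(10\tau)$ open pairs.

Each tile belongs to at most $h/\tau$ open pairs, so there are at most $nR^{-d}h/\tau$ open pairs. If there are at least $20nR^{-d}$ survivors, the total occupation of the open pairs is at least $2nR^{-d}h/\tau$. A tile holds at most $R^d$ particles. Hence the number of trials is at least $nR^{-2d}h/\tau$, which exceeds $k$ because $h=5^\tau$. Now \eqref{survivors} follows from \eqref{trials}.

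\medskip\noindent{\bf(Step 4: conclusion.)}
Every site with $\kappa\ge h$ is touched by the lower crust. The number of the other sites of $\Lambda$ is $\lesssim nh/H$, which is less than $nR^{-d}$ by \eqref{scales}. Thus, outside an event of probability $4^{-n}$, the two final configurations differ at no more than $21nR^{-d}$ sites. The stationary copy is uniform. So any given final configuration of the first copy has probability at most
\[
4^{-n}\Big(1+\sum_{j\le21nR^{-d}}\binom nj3^j\Big).
\]
Since $n\lesssim r^dN$ and $R^d\ge r^{d-1/2}$, the logarithm of the bracket is $\lesssim nR^{-d}\log R\lesssim Nr^{1/2}\log r$. This is less than $r^{2/3}N$.
\end{proof}

\subsection{Proof of the uniform estimate}

\begin{proof}[Proof of Theorem \ref{uniform}]
Let $K$ be the transition matrix of the Pauli chain through the gates of the core in the layers $t_*+1,\dots,t_*+H$. These include every gate of those layers that touches $B(x_*,4\ell)$, because $2H-4\ell-1\ge H+h$.

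By Theorem \ref{UC}, the nonnegative matrix $\Pi_Q^1K\Pi_{Q'}^0$ has row sums at most $\eta^6$. Its column sums are at most $1$. For $\Pi_Q^0K\Pi_{Q'}^1$ the roles of rows and columns are exchanged, since we can read the layers backwards. Schur's test gives
\begin{equation}\label{schur}
\|\Pi_Q^\sigma K\Pi_{Q'}^{1-\sigma}\|\le\eta^3,\qquad\sigma\in\{0,1\}.
\end{equation}
The same holds with $(Q,Q')$ replaced by $(Q,Q)$ or $(Q',Q)$. If both projections of the wall are inserted at time $t_*$, we use
\[
\|\Pi_Q^\sigma\Pi_{Q'}^{1-\sigma}K\|\le\|\Pi_Q^\sigma K\Pi_Q^{1-\sigma}\|+\|\Pi_{Q'}^{1-\sigma}K\Pi_Q^\sigma\|\le2\eta^3 .
\]
The other layers of the core are contractions. So $\|w_0\|\le2\eta^3$ in all cases.

In the basis $(f_b)$, the coordinates of $w_-^\top f_b$ and of $w_+f_{b'}$ are the probability vectors described in Lemma \ref{smoothing}. The squared Euclidean norm of a probability vector is at most its largest entry. By \eqref{norm W},
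\[
\|W\|\le4^n\max_{b,b'}\|w_-^\top f_b\|_2\,\|w_0\|\,\|w_+f_{b'}\|_2\le2\eta^3\exp\{r^{2/3}N\}\le\eta^2.\qedhere
\]
\end{proof}

\section{Elimination of the measurement record and the proof of the main theorems}\label{sec proof}

We treat the two theorems together. In {\bf case (V)}, $A$ is the cube of Theorem \ref{volume} and $\rho_0$ is arbitrary. In {\bf case (P)}, $A=V$ and $\rho_0$ is maximally mixed. We assume that $L\ge20H$, $T\ge5H$ and
\begin{equation}\label{p0}
p\le p_0:=(11H)^{-d-1}\eta .
\end{equation}

\subsection{Coarse-grained spins}

Let $M=\lfloor L/\ell\rfloor$ and $J=\lfloor T/H\rfloor-4$. For $z\in\{0,\dots,M-1\}^d$ and $1\le j\le J$, put
\[
x_z=\lfloor zL/M\rfloor,\qquad Q_z=x_z+\{0,\dots,\ell-1\}^d,\qquad t_j=T-(j+1)H .
\]
The blocks $Q_z$ are disjoint, and $\diam(Q_z\cup Q_{z'})\le3\ell$ for nearest neighbors $z,z'\in(\Z/M\Z)^d$. The index $j$ runs backwards in time, with $t_1=T-2H$ and $3H\le t_J<4H$.

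The coarse lattice is $(\Z/M\Z)^d\times\{0,\dots,J\}$ in case (V), and $(\Z/M\Z)^d\times\{0,\dots,J+1\}$ in case (P), with nearest-neighbor edges. The vertices with $1\le j\le J$ are {\bf free}, and carry variable spins $\sigma(z,j)\in\{0,1\}$. The other spins are fixed:
\[
\sigma(z,0)=\mathbf 1_{\{x_z\in A\}},\qquad\sigma(z,J+1)=0 .
\]
An edge is {\bf broken} if its two spins differ.

Fix the gates and the marks. A record $m$ of outcomes determines an unnormalized evolution, in which each measurement acts as conjugation by the projection onto its outcome. Let $\omega_m(\sigma)$ be the image of $\rho_0$ under this evolution when $\Pi_{Q_z}^{\sigma(z,j)}$ is inserted at time $t_j$, for every free vertex $(z,j)$. For a function $\varphi$ of the free spins, define
\[
\omega_m(\varphi)=\sum_\sigma\varphi(\sigma)\,\omega_m(\sigma),\qquad\Phi(\varphi)=\sum_m\|\tr_{V\setminus A}\omega_m(\varphi)\|_2 .
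\]
Then $\Phi$ is a random seminorm. Since $\Pi_Q^0+\Pi_Q^1=\mathrm{id}$, the operator $\omega_m(1)$ is the conditional state multiplied by its Born probability. Thus
\begin{equation}\label{goal}
\E\,\Phi(1)=\E\,\big(\tr\rho_{T,A}^2\big)^{1/2}.
\end{equation}
Likewise, if $\varphi$ is the indicator of prescribed spins on a set $\mathcal U$ of free vertices, then $\omega_m(\varphi)$ is obtained by inserting the projections at $\mathcal U$ only.

Let $\mcX$ be the set of {\bf exceptional} edges. These are the broken edges inside the level $j=0$, and the edges $\{(z,0),(z,1)\}$ for which $B(x_z,5H)$ meets both $A$ and $V\setminus A$. The set $\mcX$ is deterministic, and it is empty in case (P). Every broken edge outside $\mcX$ has a free endpoint.

For an edge $\mathfrak e$ with a free endpoint, choose such an endpoint $(z,j)$ with $j$ maximal. The \emph{base point} of $\mathfrak e$ is $(x_z,t_j)$, and its \emph{neighborhood} is
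\[
\mcN(\mathfrak e)=B(x_z,5H)\times[t_j-5H,\,t_j+5H].
\]
We call $\mathfrak e$ {\bf clean} if $\mcN(\mathfrak e)$ contains no marked point. By \eqref{p0}, this fails with probability at most $\eta$.

\subsection{Eliminating the record}

\begin{prop}\label{elimination}
Fix the marks. Let $\varphi$ be the indicator of prescribed spins on a set $\mathcal U$ of free vertices. Let $F_0$ be a set of clean, non-exceptional edges with disjoint neighborhoods. Suppose that their free endpoints lie in $\mathcal U$, and that they are all broken under the prescribed spins. Then the average over the gates satisfies
\[
\E_{\rm gates}\,\Phi(\varphi)\le3^{N\#\mathcal U}\,\eta^{\#F_0}.
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{elimination}]
{\bf(Step 1: the other projections.)}
Use Lemma \ref{projections}(1) to expand the projections at those vertices of $\mathcal U$ which are not endpoints of edges of $F_0$. Each term inserts fixed Pauli matrices, which we absorb into the gates of the next layer. The new gates are still independent $2$-designs. By the triangle inequality, it suffices to prove the bound $\eta^{\#F_0}$ for a circuit whose only projections are at the free endpoints of $F_0$.

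\medskip\noindent{\bf(Step 2: edges with a fixed endpoint.)}
Suppose that $F_0$ contains $\mathfrak e=\{(z,J),(z,J+1)\}$. Then we are in case (P), and $\sigma(z,J)=1$. The gates in the causal past of $Q_z$ at time $t_J$ lie in $\mcN(\mathfrak e)$, which contains no measurement and no other projection. We may apply these gates first, and they fix $\rho_0$. No other operation touches $Q_z$ before time $t_J$. So the evolving operator is a combination of strings that are trivial on $Q_z$, and $\Pi^1_{Q_z}$ annihilates it. Thus $\Phi=0$.

Suppose next that $F_0$ contains $\mathfrak e=\{(z,0),(z,1)\}$. For the same reason, the gates in the causal future of $Q_z$ at time $t_1$ may be applied last. Since $\mathfrak e\notin\mcX$, they act entirely inside $A$ or entirely outside $A$. So deleting them does not change $\Phi$. Once they are deleted, the projection on $Q_z$ may be applied last. If $Q_z\subset V\setminus A$, it is $\Pi^1_{Q_z}$, and the partial trace gives $\Phi=0$. If $Q_z\subset A$, it is $\Pi^0_{Q_z}$.

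We may therefore assume that the edges of $F_0$ with a fixed endpoint contribute a final map $\Theta$, which is a product of projections $\Pi^0_Q$ over $k_1$ disjoint blocks in $A$. Let $\mathsf S$ be the tensor product of the operators $\swap^0_Q$ for these blocks with the swap on the rest of $A$. By Parseval's identity, \eqref{swap} and Lemma \ref{projections}(2), every Hermitian operator $B$ on $A$ satisfies
\begin{equation}\label{top}
\|\Theta B\|_2^2=\tr[(B\otimes B)\,\mathsf S],\qquad\text{and}\qquad\|\mathsf S\|\le\eta^{2k_1}.
\end{equation}

\medskip\noindent{\bf(Step 3: cutting out the lenses.)}
Each of the other $k_2=\#F_0-k_1$ edges has two free endpoints. Its two projections form a wall in the lens centered at its base point. This lens lies within the layers $1,\dots,T$ and within the neighborhood of the edge. So the $k_2$ lenses are disjoint, contain no measurement, and are unaffected by Step 2. Condition on all the gates outside the lenses.

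We define an auxiliary circuit by deleting the lenses, their walls and $\Theta$. For each lens and each qubit $x$ that it touches, we do the following at the time of its first gate on $x$. We move the qubit into a new \emph{input} register. We then replace it by one half of the state $\Omega=(|00\rangle+|11\rangle)/\sqrt2$, whose other half is a new \emph{output} register.

The auxiliary circuit consists only of isometries and measurements. Let $\nu_m$ be its unnormalized final state for the record $m$, restricted to $A$ and the new registers. Then $\nu_m$ does not depend on the gates in the lenses, and
\begin{equation}\label{born}
\nu_m\ge0,\qquad\sum_m\tr\nu_m=1 .
\end{equation}

Every operator $B$ involving a qubit $x$ equals $\sum_P\frac P2\otimes\tr_x(PB)$. Moreover,
\[
\tr_{\rm out}\big[|\Omega\rangle\langle\Omega|\,(I\otimes P^\top)\big]=\tfrac12P .
\]
Apply the first identity to each wire entering a lens, and the second to each wire leaving it. These are all the wires that join the lens to the rest of the circuit, because its gates are consecutive on each qubit. Hence the output on $A$ of the circuit with the lenses is $\Theta B_m$, where
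\[
B_m=\sum_{(P_i,P_i')_{i\le k_2}}\ \prod_ie_i(P_i,P_i')\ \tr_{\rm in,out}\Big[\nu_m\bigotimes_i\big(P_i\otimes(P_i')^\top\big)\Big].
\]
Here $e_i$ is the matrix of the $i$-th lens with its wall. The string $P_i$ acts on the input registers of that lens, and $(P_i')^\top=\pm P_i'$ acts on its output registers.

Now average over the gates in the lenses. The lenses are independent, so \eqref{lens moment}, \eqref{top} and Theorem \ref{uniform} give
\[
\E\|\Theta B_m\|_2^2=\tr\Big[(\nu_m\otimes\nu_m)\Big(\mathsf S\otimes\bigotimes_iW_i\Big)\Big]\le(\tr\nu_m)^2\,\eta^{2k_1+2k_2}.
\]
By the Cauchy--Schwarz inequality, $\E\|\Theta B_m\|_2\le\eta^{\#F_0}\tr\nu_m$. Summing over $m$ with \eqref{born} completes the proof.
\end{proof}

\subsection{The contour expansion}\label{sec contours}

Two edges of the coarse lattice are \emph{adjacent} if they lie on a common unit square. A {\bf contour} is a nonempty connected set of edges. Let $\Gamma(\sigma)$ be the set of connected components of the broken edges. Each unit square has an even number of broken edges, and they all belong to one component. Hence
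\begin{equation}\label{even}
\text{every $\gamma\in\Gamma(\sigma)$ contains an even number of edges of every unit square.}
\end{equation}
The adjacency relation has bounded degree. So at most $C_1^k$ contours with $k$ edges contain a given edge, where $C_1=C_1(d)$. For a family $\mcF$ of contours, write $|\mcF|=\sum_{\gamma\in\mcF}\#\gamma$.

\begin{lem}\label{peierls}
If $r$ is large enough in terms of $d$, the following holds. Let $\mcC$ be a deterministic family of contours, and let $k_*\ge1\vee2\#\mcX$. Suppose that
\begin{equation}\label{hypotheses}
|\Gamma(\sigma)\cap\mcC|\ge k_*\ \text{ for every }\sigma,\qquad\sum_{\gamma\in\mcC}(4C_1)^{-\#\gamma}\le k_* .
\end{equation}
Then $\E\,\Phi(1)\le e^{-k_*}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{peierls}]
For $\mcF\subset\mcC$, put
\[
\mu(\mcF)=\sum_{\mcF'\subset\mcF}(-1)^{\#(\mcF\setminus\mcF')}\mathbf 1_{\{|\mcF'|\ge k_*\}},\qquad\varphi_\mcF(\sigma)=\mathbf 1_{\{\mcF\subset\Gamma(\sigma)\}}.
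\]
Then $|\mu(\mcF)|\le2^{|\mcF|}$, and $\mu(\mcF)=0$ if $|\mcF|<k_*$. By M\"obius inversion and the first hypothesis,
\begin{equation}\label{mobius}
1=\sum_{\mcF\subset\mcC:\ |\mcF|\ge k_*}\mu(\mcF)\,\varphi_\mcF .
\end{equation}

Consider a term with $\varphi_\mcF\ne0$, and let $F$ be the union of its contours. They are disjoint, so $\#F=|\mcF|$. The function $\varphi_\mcF$ depends only on the free spins of the unit squares that contain an edge of $F$. There are at most $C_2\#F$ such spins, where $C_2=C_2(d)$. So $\varphi_\mcF$ is a sum of at most $2^{C_2\#F}$ indicators of prescribed values of these spins, and all the edges of $F$ are broken in each of them.

At least half of the edges of $F$ are non-exceptional. Since $H/\ell=40d$, each neighborhood meets a number of others that is bounded in terms of $d$. We can thus fix a set $F'\subset F\setminus\mcX$ with disjoint neighborhoods and $\#F'\ge c_1\#F$, where $c_1=c_1(d)>0$.

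Apply Proposition \ref{elimination} with $F_0$ the set of clean edges of $F'$. The edges of $F'$ are clean independently, each with probability at least $1-\eta$. Hence $\E\,\eta^{\#F_0}\le(2\eta)^{\#F'}$, and
\[
\E\,\Phi(\varphi_\mcF)\le\delta^{|\mcF|},\qquad\delta:=(2\cdot3^N)^{C_2}(2\eta)^{c_1}.
\]
Since $\eta=\exp\{-4^{-d-4}rN\}$, we have $\delta\to0$ as $r\to\infty$. {\bf We now fix $r$} so that all the earlier estimates hold and $2e^2\delta\le(4C_1)^{-1}$. By \eqref{mobius} and the second hypothesis,
\[
\E\,\Phi(1)\le\sum_{|\mcF|\ge k_*}(2\delta)^{|\mcF|}\le e^{-2k_*}\prod_{\gamma\in\mcC}\big(1+(2e^2\delta)^{\#\gamma}\big)\le e^{-k_*}.\qedhere
\]
\end{proof}

From now on, $\ell$, $H$ and $p_0$ are constants that depend only on $d$.

\subsection{Proof of the volume law}

\begin{proof}[Proof of Theorem \ref{volume}]
Let $a'=\lceil aM/L\rceil$. Then $\sigma(z,0)=1$ exactly for $z\in\{0,\dots,a'-1\}^d$. We have
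\[
a'\ge\frac a{2\ell},\qquad2a'-2\le M-1,\qquad\#\mcX\lesssim(a')^{d-1}.
\]
Put $k_*=(a')^{d-1}\big((a'-1)\wedge J\big)$. If $a\wedge T\ge C$ with $C$ large enough, then $L\ge20H$, $T\ge5H$,
\[
k_*\ge1\vee2\#\mcX,\qquad k_*\ge c\,a^{d-1}(a\wedge T).
\]

Let $\mcC$ be the family of contours that contain a broken edge of the level $j=0$. Such edges belong to $\mcX$, so the sum in \eqref{hypotheses} is at most $\#\mcX\sum_{k\ge1}4^{-k}\le k_*$.

To verify the first hypothesis, fix $\sigma$, and let $F$ be the union of the contours in $\Gamma(\sigma)\cap\mcC$. Fix $z_2,\dots,z_d\in\{0,\dots,a'-1\}$ and $1\le i\le(a'-1)\wedge J$. In the corresponding $(z_1,j)$-plane, consider the rectangle
\[
[a'-i,\ a'-1+i]\times[0,i].
\]
By \eqref{even}, its boundary contains an even number of edges of $F$. The side $j=0$ contains exactly one. So the other three sides contain at least one. These three-sided paths are edge-disjoint for different choices of $(z_2,\dots,z_d,i)$, and hence $\#F\ge k_*$.

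The theorem now follows from Lemma \ref{peierls} and \eqref{goal}.
\end{proof}

\subsection{Proof of the slow purification}

\begin{proof}[Proof of Theorem \ref{purification}]
We first note that $\E\|\rho_T\|_2$ is nondecreasing in $T$. Gates do not change the norm. If $(\pi_m)$ is a projective measurement, then $\pi_m\rho\,\pi_m$ and $\rho^{1/2}\pi_m\rho^{1/2}$ have the same nonzero eigenvalues, so
\[
\sum_m\|\pi_m\rho\,\pi_m\|_2=\sum_m\|\rho^{1/2}\pi_m\rho^{1/2}\|_2\ge\|\rho\|_2 .
\]
Put $k_*=M^d\ge(L/2\ell)^d$. By monotonicity, it suffices to consider $T=2^{k_*}$.

Let $\mcC$ be the family of contours with at least $k_*$ edges. The coarse lattice has at most $(d+1)k_*T$ edges. So the sum in \eqref{hypotheses} is at most
\[
(d+1)\,k_*2^{k_*}\sum_{k\ge k_*}4^{-k},
\]
which is less than $k_*$ for large $L$.

Now fix $\sigma$. Each column $\{z\}\times\{0,\dots,J+1\}$ starts with spin $1$ and ends with spin $0$. Hence some $\gamma\in\Gamma(\sigma)$ contains an odd number of edges of the column $z=0$. The levels $j=0$ and $j=J+1$ contain no broken edge. By \eqref{even}, the numbers of edges of $\gamma$ in two neighboring columns therefore have the same parity. So $\gamma$ contains an edge of each of the $M^d$ columns, and $\gamma\in\mcC$.

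Lemma \ref{peierls} and \eqref{goal} give $\E\|\rho_T\|_2\le e^{-k_*}$, as required.
\end{proof}

\appendix
\section{Proof of Corollary \ref{transition}}\label{appendix}

The lower bound follows from Theorem \ref{volume} and Remark \ref{entropies}. For the upper bound, we recall the percolation argument of \cite{Aha00,SRN19}.

Let $p>2/3$ and $q=3(1-p)<1$. Join two gates of consecutive layers if they share a qubit which is not measured between them. Each gate has at most four such links. So the probability that a self-avoiding path of $k$ links starts at a given gate is at most $\frac43q^k$.

Given the outcomes, each measured wire carries a projection of rank one. Since $\rho_0$ is a pure product state, $\rho_T$ is a product of pure states, one for each cluster of gates that meets the last layer. Therefore $S_0(\rho_{T,A})$ is at most $\log2$ times the number of $x\in A$ whose factor contains a qubit outside $A$.

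If $x$ is at distance $k$ from $V\setminus A$, this requires a path of at least $k-1$ links starting at the last gate on $x$. There are at most $2d\,a^{d-1}$ sites at each such distance. Hence, for every $\alpha\ge0$,
\[
\E S_\alpha(\rho_{T,A})\le\E S_0(\rho_{T,A})\le2d\,a^{d-1}\log2\sum_{k\ge1}\frac43q^{k-1}=C(d,p)\,a^{d-1}.
\]
This completes the proof. \qed

\begin{thebibliography}{CBQA20}

\bibitem[Aha00]{Aha00} D.~Aharonov. Quantum to classical phase transition in noisy quantum computers. {\em Phys. Rev. A}, 62:062311, 2000.

\bibitem[BCA20]{BCA20} Y.~Bao, S.~Choi, and E.~Altman. Theory of the phase transition in random unitary circuits with measurements. {\em Phys. Rev. B}, 101:104301, 2020.

\bibitem[BGLS25]{BGLS25} A.~Bene Watts, D.~Gosset, Y.~Liu, and M.~Soleimanifar. Quantum advantage from measurement-induced entanglement in random shallow circuits. {\em PRX Quantum}, 6:010356, 2025.

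\bibitem[CBQA20]{CBQA20} S.~Choi, Y.~Bao, X.-L. Qi, and E.~Altman. Quantum error correction in scrambling dynamics and measurement-induced phase transition. {\em Phys. Rev. Lett.}, 125:030505, 2020.

\bibitem[CNPS19]{CNPS19} A.~Chan, R.~M. Nandkishore, M.~Pretko, and G.~Smith. Unitary-projective entanglement dynamics. {\em Phys. Rev. B}, 99:224307, 2019.

\bibitem[FHH21]{FHH21} L.~Fidkowski, J.~Haah, and M.~B. Hastings. How dynamical quantum memories forget. {\em Quantum}, 5:382, 2021.

\bibitem[FKNV23]{FKNV23} M.~P.~A. Fisher, V.~Khemani, A.~Nahum, and S.~Vijay. Random quantum circuits. {\em Annu. Rev. Condens. Matter Phys.}, 14:335--379, 2023.

\bibitem[FVVY21]{FVVY21} R.~Fan, S.~Vijay, A.~Vishwanath, and Y.-Z. You. Self-organized error correction in random unitary circuits with measurement. {\em Phys. Rev. B}, 103:174309, 2021.

\bibitem[GH20]{GH20} M.~J. Gullans and D.~A. Huse. Dynamical purification phase transition induced by quantum measurements. {\em Phys. Rev. X}, 10:041020, 2020.

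\bibitem[HL09]{HL09} A.~W. Harrow and R.~A. Low. Random quantum circuits are approximate 2-designs. {\em Comm. Math. Phys.}, 291:257--302, 2009.

\bibitem[Imb21]{Imb21} J.~Z. Imbrie. Localization and eigenvalue statistics for the lattice Anderson model with discrete disorder. {\em Rev. Math. Phys.}, 33(8):2150024, 2021.

\bibitem[JYVL20]{JYVL20} C.-M. Jian, Y.-Z. You, R.~Vasseur, and A.~W.~W. Ludwig. Measurement-induced criticality in random quantum circuits. {\em Phys. Rev. B}, 101:104302, 2020.

\bibitem[KRPS18]{KRPS18} C.~W. von Keyserlingk, T.~Rakovszky, F.~Pollmann, and S.~L. Sondhi. Operator hydrodynamics, OTOCs, and entanglement growth in systems without conservation laws. {\em Phys. Rev. X}, 8:021013, 2018.

\bibitem[LCF18]{LCF18} Y.~Li, X.~Chen, and M.~P.~A. Fisher. Quantum Zeno effect and the many-body entanglement transition. {\em Phys. Rev. B}, 98:205136, 2018.

\bibitem[LCF19]{LCF19} Y.~Li, X.~Chen, and M.~P.~A. Fisher. Measurement-driven entanglement transition in hybrid quantum circuits. {\em Phys. Rev. B}, 100:134306, 2019.

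\bibitem[LLZ26]{LLZ26} L.~Li, S.~Liu, and L.~Zhang. Localization near the edge for the lattice Anderson--Bernoulli model on general dimension. {\em arXiv:2609.30209}, 2026.

\bibitem[LSZ26]{LSZ26} S.~Liu, Y.~Shi, and Z.~Zhang. Anderson localization for the hierarchical Anderson--Bernoulli model on $\Z^d$. {\em arXiv:2604.18989}, 2026.

\bibitem[LZ22]{LZ22} L.~Li and L.~Zhang. Anderson--Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle. {\em Duke Math. J.}, 171(2):327--415, 2022.\bibitem[MHM25]{MHM25} M.~McGinley, W.~W. Ho, and D.~Malz. Measurement-induced entanglement and complexity in random constant-depth 2D quantum circuits. {\em Phys. Rev. X}, 15:021059, 2025.

\bibitem[NRSR21]{NRSR21} A.~Nahum, S.~Roy, B.~Skinner, and J.~Ruhman. Measurement and entanglement phase transitions in all-to-all quantum circuits, on quantum trees, and in Landau-Ginsburg theory. {\em PRX Quantum}, 2:010352, 2021.

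\bibitem[NVH18]{NVH18} A.~Nahum, S.~Vijay, and J.~Haah. Operator spreading in random unitary circuits. {\em Phys. Rev. X}, 8:021014, 2018.

\bibitem[ODP07]{ODP07} R.~Oliveira, O.~C.~O. Dahlsten, and M.~B. Plenio. Generic entanglement can be generated efficiently. {\em Phys. Rev. Lett.}, 98:130502, 2007.

\bibitem[Rai99]{Rai99} E.~M. Rains. Quantum shadow enumerators. {\em IEEE Trans. Inform. Theory}, 45(7):2361--2366, 1999.

\bibitem[SRN19]{SRN19} B.~Skinner, J.~Ruhman, and A.~Nahum. Measurement-induced phase transitions in the dynamics of entanglement. {\em Phys. Rev. X}, 9:031009, 2019.

\end{thebibliography}
\end{document}
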